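\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
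\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}

\begin{document}

\title[Fractional NLS with white noise data]
{Fractional nonlinear Schr\"odinger equation with white noise initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized cubic nonlinear Schr\"odinger equation on the circle with dispersion $|\partial_x|^\al$. For every $\al>2$, which is the whole subcritical range, we construct global dynamics with white noise initial data and prove that white noise is invariant. The solution is the limit of the frequency truncated solutions, and it is unique in a class of solutions with white noise marginals. Within this range, invariance was known for $\al=4$ and for $\al>5$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fractional nonlinear Schr\"odinger equation}

This paper concerns the cubic fractional nonlinear Schr\"odinger equation (fNLS) on the circle $\T=\R/2\pi\Z$:
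\begin{equation}\label{fNLS0}
\begin{cases}
i\partial_t u=|\partial_x|^\al u+\ld|u|^2u\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R\times\T,
\end{equation}
where $\ld=\pm1$. The initial datum is the spatial white noise
\[
u_0(x)=\sum_{n\in\Z}g_ne^{inx},
\]
where the $g_n$ are independent standard complex Gaussian variables. We denote its law by $\mu$, and we normalize the measure on $\T$ to have mass one. Formally, $\mu$ has density proportional to $\exp(-\|u\|_{L^2}^2)$. Since \eqref{fNLS0} is Hamiltonian and conserves the $L^2$-norm, one expects $\mu$ to be invariant. The difficulty is to construct the dynamics, because $u_0\in H^s(\T)$ only for $s<-\frac12$.

For the KdV equation, invariance of white noise was proved by Quastel and Valk\'o \cite{QV} and by Oh \cite{Oh} on the circle, and by Killip, Murphy, and Vi\c{s}an \cite{KMV} on the line. See \cite{OQV} for evidence in the case of cubic equations. There the mass of $u_0$, which is infinite, has to be removed from the nonlinearity. One therefore studies the Wick ordered fNLS:
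\begin{equation}\label{fNLS}
i\partial_t u=|\partial_x|^\al u+\ld\N(u),
\qquad
\N(u)=\Big(|u|^2-2\int_\T|u|^2dx\Big)u.
\end{equation}
For $L^2$-solutions, \eqref{fNLS} differs from \eqref{fNLS0} only by a phase rotation.

We first review what is known about \eqref{fNLS}. White noise is subcritical exactly when $\al>2$; see Subsection \ref{SUB:crit}. For $\al=4$, Oh, Tzvetkov, and Wang \cite{OTW} constructed global dynamics and proved invariance of $\mu$, using a random gauge transform and an expansion of infinite order. Brun, Li, Liu, and Zine \cite{BLLZ} proved deterministic global well-posedness in negative Sobolev spaces, and their result yields invariance of $\mu$ for $\al>5$. They raised the problem of treating white noise for
\begin{equation}\label{open}
2<\al\le5,\qquad \al\ne4.
\end{equation}
The critical case $\al=2$, where the equation is completely integrable, is the subject of the recent preprint \cite{WN}. Our goal is to treat the whole range \eqref{open}.

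Our starting point is the work of Forlano, Oh, and Wang \cite{FOW} on the stochastic cubic NLS, which builds on Gr\"unrock and Herr \cite{GH}. Near criticality, an approach in Sobolev spaces calls for expansions of arbitrarily high order. The idea of \cite{FOW} is to avoid them by measuring the random field in the Fourier--Lebesgue norm
\[
\|f\|_{\FL^{s,p}}=\|\jb{n}^s\widehat f(n)\|_{\ell^p_n},
\qquad \jb{n}=(1+n^2)^{\frac12},
\]
with $p$ large, so that white noise has regularity almost zero. The temporal regularity is taken just below that of Brownian motion, at the price of a small power of the frequency. The nonlinear estimate then follows from H\"older's inequality and a counting bound.

The counting bound in \cite{FOW} is the divisor estimate, and we know no substitute for it when $\al$ is not an integer. We therefore apply this idea to the coefficients of the \emph{linearized} equation, where convexity of $|n|^\al$ is the only counting information needed.

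Let $\PP_N$ be the projection onto the frequencies $|n|\le N$, let $S(t)=e^{-it|\partial_x|^\al}$, and let $u^N$ be the global solution of
\begin{equation}\label{fNLSN}
i\partial_tu^N=|\partial_x|^\al u^N+\ld\PP_N\N(u^N),
\qquad u^N|_{t=0}=\PP_Nu_0.
\end{equation}

\begin{theorem}\label{THM:1}
Let $\al>2$ and $\ld=\pm1$. There are measurable maps $\Phi_t$, $t\in\R$, such that $u(t)=\Phi_t(u_0)$ has the following properties for all $T>0$, $2\le p<\infty$, and $s<-\frac1p$.

\smallskip\noindent
\textup{(i) (Convergence).} As $N\to\infty$, we have $u^N\to u$ in $L^p\big(\mu;C([-T,T];\FL^{s,p}(\T))\big)$.

\smallskip\noindent
\textup{(ii) (Equation).} The limit solves \eqref{fNLS}: in the same space,
\[
u(t)=S(t)u_0-i\ld\lim_{M\to\infty}\int_0^tS(t-t')\PP_M\N(\PP_Mu)(t')\,dt'.
\]

\noindent
\textup{(iii) (Invariance).} Each $\Phi_t$ preserves $\mu$. For all $t,t'\in\R$, we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere.

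\smallskip\noindent
\textup{(iv) (Uniqueness).} The process $u$ is a white noise solution of \eqref{fNLS} in the sense of Definition \ref{DEF:sol}. Every such solution $\widetilde u$, on any probability space, satisfies $\widetilde u(t)=\Phi_t(\widetilde u(0))$ almost surely for each $t$.
\end{theorem}

A white noise solution is a process that has law $\mu$ at each time and satisfies a quantitative chain rule for polynomials in its Fourier coefficients. It is not assumed to be a function of its initial value. The case $p=2$ of (i) gives convergence in $H^s(\T)$ for every $s<-\frac12$.

The proof has three steps.

(a) We regard the Liouville equation for polynomial observables as a Young differential equation. This shows that the truncated solutions have at least the Fourier--Lebesgue regularity of a Brownian motion, uniformly in $N$. It also shows that two truncations agree over a short time $\tau$ up to an error $N^{-\kappa}+\tau^A$, where $A$ is arbitrary.

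(b) We prove a trilinear estimate for the linearized equation, with the coefficients measured as in \cite{FOW}. It controls perturbations in $H^{-\rho}$ for a small $\rho>0$. This is far from enough to subtract two solutions, which only lie in $H^{-\frac12-}$.

(c) By the Gaussian Poincar\'e inequality, step (b) implies that an observable transported by the flow depends weakly on the high frequencies. This lets us add up the short time errors from step (a).

Several of these tools have earlier sources. Rough integration in the interaction representation was used for KdV by Gubinelli \cite{Gub}. The a priori bound in (a) is in the spirit of the unbounded rough drivers of Bailleul and Gubinelli \cite{BG}. Gubinelli and Perkowski \cite{GP} estimated the generator of the stochastic Burgers equation on Fock space. Step (c) is a quantitative form of Nelson's invariant domain argument \cite[Theorem VIII.10]{RS}, with the Ornstein--Uhlenbeck smoothing familiar from Ambrosio and Figalli \cite{AF}. The use of invariance of the truncated flows goes back to Bourgain \cite{BO94}.

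\begin{remark}
(i) The only property of the real symbol $|n|^\al$ that we use is Lemma \ref{LEM:phase}. Hence Theorem \ref{THM:1} also holds for the symbol $n^2+\delta|n|^\al$, for any $\delta>0$ and $\al>2$.

\smallskip\noindent
(ii) We regularize by truncating the equation. For $\al=4$, the paper \cite{OTW} also treats the full equation with mollified data. Such approximations do not preserve white noise, and we make no claim about them. Our argument does not cover $\al=2$.
\end{remark}

\subsection{On the subcritical range}\label{SUB:crit}

This subsection explains the condition $\al>2$ and is not used in the proofs. On the line, \eqref{fNLS0} is invariant under $u\mapsto\ell^{\al/2}u(\ell^\al t,\ell x)$. This scaling preserves the homogeneous $\FL^{s,p}$-norm when $s$ equals
\[
s_{\mathrm{crit}}(p)=1-\frac1p-\frac\al2.
\]
White noise belongs to $\FL^{s,p}$ for $s<-\frac1p$. Its regularity therefore exceeds the critical one by $\frac{\al-2}2$, for every $p$.

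The Picard iteration gives the same threshold. In the notation of \eqref{phase} below, the non-resonant cubic term at frequency $n$ has variance comparable to
\[
\sum_{\nn\in\G,\ n_4=n}\Big|\int_0^te^{-it'\Omega(\nn)}dt'\Big|^2.
\]
As $|n|\to\infty$, this tends to zero if $\al>2$, is constant if $\al=2$, and diverges if $\al<2$.

\medskip

Section \ref{SEC:space} contains notation and deterministic tools. Step (a) is carried out in Section \ref{SEC:trunc}, and the trilinear estimate is proved in Section \ref{SEC:nonlin}. Section \ref{SEC:proof} completes the proof of Theorem \ref{THM:1}. Appendix \ref{SEC:gauss} collects the facts on Gaussian measures that we use.

\section{Function spaces and basic estimates}\label{SEC:space}

From now on $\al>2$ is fixed, and all constants may depend on it. We identify a distribution $u$ with the sequence $(u_n)$ of its Fourier coefficients, so that $\mu$ is a product measure on $\C^\Z$. We write $\omega_n=|n|^\al$ and use the interaction representation $v(t)=S(-t)u(t)$, that is, $v_n=e^{it\omega_n}u_n$.

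\begin{definition}
For a sequence $v=(v_n)$ of functions on $\R$, we set
\[
\|v\|_{X^{s,b}_p}=\big\|\jb{n}^s\|v_n\|_{H^b(\R)}\big\|_{\ell^p_n}.
\]
\end{definition}

This is the $X^{s,b}_{p,2}$-norm of $S(t)v(t)$ in the notation of \cite{FOW}. We use $p=\infty$ for the solution and $p=2$ for its perturbations. Let
\[
\G=\{\nn=(n_1,n_2,n_3,n_4)\in\Z^4:\ n_1-n_2+n_3=n_4,\ n_1\ne n_4,\ n_3\ne n_4\}.
\]
On $\G$, the sets $\{n_1,n_3\}$ and $\{n_2,n_4\}$ are disjoint. We put
\begin{equation}\label{phase}
\begin{gathered}
j=n_1-n_4=n_2-n_3,\qquad k=n_3-n_4,\qquad n_{\max}=\max_i|n_i|,\\
\Omega(\nn)=\omega_{n_1}-\omega_{n_2}+\omega_{n_3}-\omega_{n_4},
\end{gathered}
\end{equation}
and $\G_N=\{\nn\in\G:n_{\max}\le N\}$. The next bound is standard; see for example \cite{FT}.

\begin{lemma}\label{LEM:phase}
On $\G$, we have $|\Omega|\gtrsim|j||k|\,n_{\max}^{\al-2}$.
\end{lemma}

\begin{proof}
By the fundamental theorem of calculus,
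\[
|\Omega|=\al(\al-1)|jk|\int_0^1\!\!\int_0^1|n_4+jx+ky|^{\al-2}dx\,dy.
\]
The function $|n_4+jx+ky|$ equals $n_{\max}$ at a corner of the unit square. Since $|j|,|k|\le2n_{\max}$, it is at least $n_{\max}/2$ on the square of side $\frac18$ at that corner.
\end{proof}

\begin{lemma}\label{LEM:lin}
Let $0\le b<\frac12$, let $I$ be a compact interval with $|I|\le1$, and let $f\in C^1(I)$.

\noindent
\textup{(i)} Multiplication by $\ind_If$ is bounded on $H^{\pm b}(\R)$, with norm $\les\|f\|_{L^\infty(I)}+\|f'\|_{L^1(I)}$.

\noindent
\textup{(ii)} For $t_0\in I$, we have
\begin{align*}
\|\ind_If\|_{H^b}&\les|f(t_0)|+|I|^{1-2b}\|\ind_If'\|_{H^{-b}},\\
\|f\|_{L^\infty(I)}&\les|f(t_0)|+\|\ind_If'\|_{H^{-b}}.
\end{align*}
\end{lemma}

\begin{proof}
Indicator functions of intervals are uniformly bounded multipliers on $H^{\pm b}(\R)$. If $I=[t_-,t_+]$, then $\ind_If=f(t_-)\ind_I+\int_If'(t)\ind_{[t,t_+]}\,dt$, which gives (i). The first bound in (ii) follows from (i) and the usual estimate for the Duhamel integral \cite[Lemma 2.1]{GTV}. For the second, pair $\ind_If'$ with the indicator of a subinterval.
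\end{proof}

We write $[\,\cdot\,]_\g$ for the H\"older seminorm of order $\g$. We also need Young's integral; see \cite[Chapter 4]{FH}.

\begin{lemma}\label{LEM:young}
Let $\g>\frac12$ and let $E_1,E_2,E_3$ be Banach spaces. Let $\LL_t:E_1\to E_2$ and $Y_t:E_2\to E_3$ be bounded operators that are $\g$-H\"older on $[t_0,t_1]$ in operator norm. Then the left-point Riemann sums for $\int_{t_0}^{t_1}Y\,d\LL$ converge, and
\[
\Big\|\int_{t_0}^{t_1}Y\,d\LL-Y_{t_0}(\LL_{t_1}-\LL_{t_0})\Big\|
\les[Y]_\g[\LL]_\g\,|t_1-t_0|^{2\g}.
\]
\end{lemma}

\section{On the truncated dynamics}\label{SEC:trunc}

In this section we study the time regularity of the system
\begin{equation}\label{sys}
\partial_tv_n=i\ld|v_n|^2v_n-i\ld\sum_{\nn\in\G_N,\ n_4=n}e^{-it\Omega}v_{n_1}\cj{v_{n_2}}v_{n_3},
\qquad n\in\Z,
\end{equation}
with $v(0)=u_0$. Put $\Phi^N_t(u_0)=S(t)v(t)$. The maps $\Phi^N_t$ form a group on $\C^\Z$. The modes $|n|\le N$ solve \eqref{fNLSN}, which is Hamiltonian and conserves the $L^2$-norm. Each remaining mode rotates at a speed that depends only on its modulus. Hence $\Phi^N_t$ preserves $\mu$, and $v(t)$ has law $\mu$ for every $t$.

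Let $z_n$ be the coordinates on $\C^\Z$. Let $\HH_d$ be the closure in $L^2(\mu)$ of the polynomials of degree at most $d$ in finitely many $z_n,\cj{z_n}$. For a finitely supported $c:\G\to\C$, define
\begin{align*}
\mathcal R&=i\ld\sum_n|z_n|^2\big(z_n\partial_{z_n}-\cj{z_n}\partial_{\cj{z_n}}\big),\\
\mathcal A[c]&=-i\ld\sum_{\nn\in\G}\Big(c(\nn)z_{n_1}\cj{z_{n_2}}z_{n_3}\partial_{z_{n_4}}
-\cj{c(\nn)}\,\cj{z_{n_1}}z_{n_2}\cj{z_{n_3}}\partial_{\cj{z_{n_4}}}\Big),
\end{align*}
and set
\[
\LL^N_t=t\mathcal R+\mathcal A\Big[\ind_{\G_N}\int_0^te^{-it'\Omega}dt'\Big],
\qquad \LL^N_{t_0,t_1}=\LL^N_{t_1}-\LL^N_{t_0}.
\]
For a polynomial $F$, the chain rule reads
\begin{equation}\label{chain}
\frac{d}{dt}F(v(t))=\big((\partial_t\LL^N_t)F\big)(v(t)).
\end{equation}
We fix
\[
\frac12<\g<\frac{\al}{\al+2},\qquad \kappa=\frac{(1-\g)(\al-2)}2>0.
\]

\begin{proposition}\label{PROP:hol}
Let $d\ge1$ and $2\le p<\infty$. For $F\in\HH_d$ and $0\le t_1-t_0\le1$, the solution of \eqref{sys} satisfies
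\begin{align}
\|F(v(t_1))-F(v(t_0))\|_{L^p(\mu)}&\le C_{d,p}|t_1-t_0|^{\g}\|F\|_{L^2(\mu)},\label{hol1}\\
\big\|F(v(t_1))-(F+\LL^N_{t_0,t_1}F)(v(t_0))\big\|_{L^p(\mu)}&\le C_{d,p}|t_1-t_0|^{2\g}\|F\|_{L^2(\mu)}.\label{hol2}
\end{align}
The constants do not depend on $N$.
\end{proposition}

We first bound the operators $\LL^N$.

\begin{lemma}\label{LEM:fock}
For $1\le N\le N'<\infty$ and $\tau=t_1-t_0\in[0,1]$, we have
\begin{align*}
\|\LL^N_{t_0,t_1}\|_{\HH_d\to\HH_{d+2}}&\les(d+2)^2\tau^\g,\\
\|\LL^{N'}_{t_0,t_1}-\LL^N_{t_0,t_1}\|_{\HH_d\to\HH_{d+2}}&\les(d+2)^2N^{-\kappa}\tau^\g.
\end{align*}
In particular, $\LL^\infty_t=\lim_N\LL^N_t$ exists, and these bounds extend to it.
\end{lemma}

\begin{proof}
We use the operators $\sa_n=\partial_{z_n}$ and $\sfb_n=\partial_{\cj{z_n}}$ of Appendix \ref{SEC:gauss}. They satisfy $z_n=\sa_n^*+\sfb_n$ and $\cj{z_n}=\sfb_n^*+\sa_n$. Dropping the index and writing $\mathsf q=\sa^*\sa-\sfb^*\sfb$, we find that the $n$th summand of $\mathcal R$ is $i\ld$ times
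\[
|z|^2\mathsf q=\sa^*\sfb^*\mathsf q+\mathsf q\,\sa\sfb+2\mathsf q+(\sa^*)^2\sa^2-(\sfb^*)^2\sfb^2.
\]
Each term contains a creation and an annihilation operator. After summing in $n$, its kernel is diagonal and has norm one. By Lemma \ref{LEM:wick}, $\|\mathcal R\|_{\HH_d\to\HH_{d+2}}\les(d+2)^2$.

Now let $c$ be invariant under $n_1\leftrightarrow n_3$ and under $n_2\leftrightarrow n_4$, and suppose that $c(n_4,n_3,n_2,n_1)=\cj{c(\nn)}$. Our coefficients have these symmetries. We write $i$ for the index $n_i$. Reversing $\nn$ in the second part of $\mathcal A[c]$ gives
\begin{align*}
\mathcal A[c]&=-i\ld\sum_\G c\,\cj{z_2}z_3(z_1\sa_4-\cj{z_4}\sfb_1)\\
&=-i\ld\sum_\G c\,\big(\sfb_2^*\sa_3^*+\sa_2\sfb_3+\sa_3^*\sa_2+\sfb_2^*\sfb_3\big)\big(\sa_1^*\sa_4-\sfb_4^*\sfb_1\big).
\end{align*}
All operators in a summand commute, because $\{n_1,n_3\}\cap\{n_2,n_4\}=\emptyset$. Two of the eight terms, namely $\sfb_2^*\sfb_3\sa_1^*\sa_4$ and $-\sa_3^*\sa_2\sfb_4^*\sfb_1$, cancel after the exchanges $1\leftrightarrow3$ and $2\leftrightarrow4$.

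Four of the remaining terms have a single creation operator or a single annihilation operator. Since three entries of $\nn$ determine the fourth, their kernels have orthogonal rows or orthogonal columns. The last two terms are $\sa_1^*\sa_3^*\sa_2\sa_4$ and $-\sfb_2^*\sfb_4^*\sfb_1\sfb_3$, and we bound their kernels by Schur's test. By Lemma \ref{LEM:wick} and the symmetries of $c$,
\begin{equation}\label{Abound}
\|\mathcal A[c]\|_{\HH_d\to\HH_{d+2}}\les(d+2)^2
\bigg(\sup_{n_4}\Big(\sum_{j,k}|c|^2\Big)^{\frac12}+\sup_{n_2,n_4}\sum_{j+k=n_2-n_4}|c|\bigg).
\end{equation}

Lemma \ref{LEM:phase} and $|jk|\le4n_{\max}^2$ give $|\Omega|\gtrsim|jk|^{\frac{\al+2}4}n_{\max}^{\frac{\al-2}2}$. Hence
\[
\Big|\int_{t_0}^{t_1}e^{-it\Omega}dt\Big|\les\tau^\g|\Omega|^{\g-1}\les\tau^\g|jk|^{-\sigma}n_{\max}^{-\kappa},
\qquad \sigma=\frac{(1-\g)(\al+2)}4>\frac12.
\]
Since $(|j|^{-\sigma})_{j\ne0}\in\ell^2$, both sums in \eqref{Abound} are uniformly bounded. On $\G_{N'}\setminus\G_N$ we gain the factor $N^{-\kappa}$.
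\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:hol}]
Put $Y_tF=F(v(t))$, and let $\|\cdot\|_d$ denote the operator norm from $\HH_d$ to $L^p(\mu)$. By invariance and \eqref{hyp}, $\|Y_t\|_d\le(p-1)^{d/2}$. Let
\[
y_d=\sup_{0<t_1-t_0\le1}|t_1-t_0|^{-\g}\|Y_{t_1}-Y_{t_0}\|_d.
\]
Below, $B\ge1$ is a large constant independent of $d\ge1$ and $N$. By \eqref{chain}, we have $Y_{t_1}-Y_{t_0}=\int_{t_0}^{t_1}Y\,d\LL^N$. Since $\G_N$ is finite, \eqref{Abound} and the bound on $\mathcal R$ give the crude estimate $y_d\le C_NB^d$.

Let $\tau=t_1-t_0$ and $Y^\sharp=Y_{t_1}-Y_{t_0}-Y_{t_0}\LL^N_{t_0,t_1}$. Lemma \ref{LEM:fock} gives $\|Y_{t_0}\LL^N_{t_0,t_1}\|_d\le B^d\tau^\g$. The triangle inequality and Lemma \ref{LEM:young} give, respectively,
\begin{equation}\label{rem}
\|Y^\sharp\|_d\le B^d,\qquad \|Y^\sharp\|_d\le B^dy_{d+2}\tau^{2\g}.
\end{equation}
Taking the geometric mean of these two bounds, we obtain
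\[
1+y_d\le3B^d(1+y_{d+2})^{\frac12}.
\]
After $m$ iterations,
\[
\log(1+y_d)\le\sum_{l=0}^{m-1}2^{-l}\log(3B^{d+2l})+2^{-m}\log(1+C_NB^{d+2m}).
\]
The last term tends to zero as $m\to\infty$. This proves \eqref{hol1}, and then \eqref{rem} gives \eqref{hol2}.
\end{proof}

The estimate \eqref{hol2} still makes sense for $N=\infty$, and we use it to define solutions.

\begin{definition}\label{DEF:sol}
Let $N\le\infty$. A process $(\widetilde u(t))_{t\in\R}$ is a \emph{white noise solution at level $N$} if each $\widetilde u(t)$ has law $\mu$, and if there are $\theta>0$ and constants $C_d$ such that $\widetilde v(t)=S(-t)\widetilde u(t)$ satisfies
\begin{equation}\label{sol}
\big\|F(\widetilde v(t_1))-(F+\LL^N_{t_0,t_1}F)(\widetilde v(t_0))\big\|_{L^2}\le C_d|t_1-t_0|^{1+\theta}\|F\|_{L^2(\mu)}
\end{equation}
for all $d$, $F\in\HH_d$, and $0\le t_1-t_0\le1$. For $N=\infty$, we call $\widetilde u$ a white noise solution of \eqref{fNLS}.
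\end{definition}

For finite $N$, the process $\Phi^N_t(u_0)$ is such a solution, with constants independent of $N$. We next compare two solutions over a short time.

\begin{lemma}\label{LEM:short}
Let $N<\infty$ and $N\le N'\le\infty$, and let $\widetilde u$ be a white noise solution at level $N'$. For $A>0$, $t_0\in\R$, and $0\le\tau\le1$,
\[
\sup_n\big\|\widetilde u_n(t_0+\tau)-\big(\Phi^N_\tau(\widetilde u(t_0))\big)_n\big\|_{L^2}\le C_A(N^{-\kappa}+\tau^A).
\]
The constant depends only on $A$ and on the constants in \eqref{sol}.
\end{lemma}

\begin{proof}
Put $\widetilde Y_tF=F(\widetilde v(t))$. By \eqref{sol} and Lemma \ref{LEM:fock}, $\widetilde Y_t:\HH_d\to L^2$ is $\g$-H\"older for every $d$. Summing \eqref{sol} over fine partitions shows that its increments equal $\int\widetilde Y\,d\LL^{N'}$. Define $Y_t$ in the same way from the process $\Phi^N_{t-t_0}(\widetilde u(t_0))$. Then $\Delta=\widetilde Y-Y$ vanishes at $t_0$, and
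\[
\Delta_t=\int_{t_0}^t\Delta\,d\LL^N+\int_{t_0}^t\widetilde Y\,d(\LL^{N'}-\LL^N).
\]
Let $\delta_d$ be the $\g$-H\"older seminorm of $\Delta:\HH_d\to L^2$ on $[t_0,t_0+\tau]$. Then $\delta_d\les_d1$, and $\|\Delta_t\|_{\HH_d\to L^2}\le\tau^\g\delta_d$ on this interval. Lemmas \ref{LEM:young} and \ref{LEM:fock} give
\[
\delta_d\les_d\tau^\g\delta_{d+2}+N^{-\kappa}.
\]
Iterate this $\lceil A/\g\rceil$ times, starting from $d=1$, and take $F=z_n$.
\end{proof}

\section{Trilinear estimates}\label{SEC:nonlin}

We now estimate the linearization of the non-resonant part of \eqref{sys}. Fix $0<T_0\le1$ and
\[
\eps=\frac{\al-2}{8(\al+2)}<\frac18,\qquad b=\frac12-\eps.
\]
For dyadic $M\ge1$, let
\[
\mathcal T_M(f^1,f^2,f^3)_n=\sum_{\substack{\nn\in\G_N,\ n_4=n\\ M/2<n_{\max}\le M}}e^{-it\Omega}f^1_{n_1}\cj{f^2_{n_2}}f^3_{n_3}.
\]
Given the solution $v$ of \eqref{sys}, define the real-linear operator
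\[
\mathcal B_M\psi=-i\ld\ind_{[0,T_0]}\big(\mathcal T_M(\psi,v,v)+\mathcal T_M(v,\psi,v)+\mathcal T_M(v,v,\psi)\big),
\]
and let $\Lambda_M=\Lambda_M(u_0)$ be its norm from $X^{0,b}_2$ to $X^{0,-b}_2$.

\begin{proposition}\label{PROP:tri}
For every $p<\infty$, we have $\|\Lambda_M\|_{L^p(\mu)}\les_pM^{-\frac{\al-2}4}$, uniformly in $N$.
\end{proposition}

We need two lemmas. For sequences $f,h$ of functions of $t$, let
\[
Z_j(f,h)=\sum_ne^{-it(\omega_{n+j}-\omega_n)}f_{n+j}\cj{h_n}.
\]
This is the $j$th Fourier coefficient of $S(t)f\cdot\cj{S(t)h}$, and $Z_{-j}(h,f)=\cj{Z_j(f,h)}$. The first lemma is where the method of \cite{FOW} enters. One factor is measured in the Fourier--Lebesgue norm, and taking $b<\frac12$ costs only a small power.

\begin{lemma}\label{LEM:bil}
Let $j\ne0$, and suppose that $h$ has at most $K$ nonzero components. Then
\[
\|Z_j(f,h)\|_{L^2(\R)}\les K^{2\eps}\|f\|_{X^{0,b}_\infty}\|h\|_{X^{0,b}_2}.
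\]
\end{lemma}

\begin{proof}
Put $\beta=\frac12-2\eps$ and $\xi_n=\omega_{n+j}-\omega_n$. By Lemma \ref{LEM:phase}, $|\xi_n-\xi_m|\gtrsim1$ for $n\ne m$. Hence, summing over the support of $h$,
\[
\sup_{\xi\in\R}\sum_n\jb{\xi+\xi_n}^{-2\beta}\les K^{4\eps}.
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality in $n$,
\[
\|Z_j(f,h)\|_{L^2}^2\les K^{4\eps}\sum_n\|f_{n+j}\cj{h_n}\|_{H^\beta}^2.
\]
We conclude with the product estimate $H^b(\R)\cdot H^b(\R)\subset H^{2b-\frac12}(\R)=H^\beta(\R)$.
\end{proof}

Fix a real $\eta\in C_c^\infty((-2,2))$ that equals $1$ on $[0,1]$, and put $w=\eta v$. Fix a real Schwartz function $\varphi$ with $\int\varphi=1$ whose Fourier transform is supported in $[-c_0,c_0]$, where $c_0>0$ is small. Given $L\ge1$, let $\Pi_<$ be convolution in time with $L\varphi(L\,\cdot)$, and let $\Pi_>=1-\Pi_<$. Define $q$ and $r$ by $\frac1q=\eps$ and $\frac1r=\frac12-\eps$. Since $H^\eps(\R)\subset L^r(\R)\cap L^2(\R)$, we have
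\begin{equation}\label{mod}
\|\Pi_<\psi\|_{L^a_t\ell^2}+L^{\frac12-2\eps}\|\Pi_>\psi\|_{L^a_t\ell^2}\les\|\psi\|_{X^{0,b}_2},
\qquad a\in\{2,r\}.
\end{equation}

\begin{lemma}\label{LEM:field}
Let $q\le p<\infty$.

\noindent
\textup{(i)} We have $\big\|\|\PP_Mw\|_{X^{0,b}_\infty}\big\|_{L^p(\mu)}\les_pM^{\frac1p}$.

\noindent
\textup{(ii)} Let $\mathcal M$ be a finite set of monomials, either all of the form $z_n$, or all of the form $\cj{z_n}z_m$ with $n\ne m$. For $P\in\mathcal M$, let $l_P$ be an integer with $|l_P|\le2M$, and let $\vartheta_P$ be a deterministic, real, continuous function. For $*\in\{<,>\}$, put
\[
U_*(t,x)=\sum_{P\in\mathcal M}e^{i(l_Px+\vartheta_P(t))}\,\Pi_*[P(w)](t).
\]
Then
\[
\Big\|\|U_<\|_{L^q_tL^\infty_x}+L^{\frac12}\|U_>\|_{L^q_tL^\infty_x}\Big\|_{L^p(\mu)}\les_pM^{\frac1p}|\mathcal M|^{\frac12}.
\]
\end{lemma}

\begin{proof}
Let $F$ be a homogeneous polynomial of degree one or two with $\|F\|_{L^2(\mu)}=1$. Then $F(w(t))$ vanishes for $|t|\ge2$. By invariance, \eqref{hyp}, and \eqref{hol1},
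\begin{equation}\label{brown}
\|F(w(t))-F(w(t'))\|_{L^p(\mu)}\les_p\min(|t-t'|^{\frac12},1)
\end{equation}
for all $t,t'$. Take $F=z_n$ and use the Gagliardo formula for the $H^b$-norm. Since $0<b<\frac12$, Minkowski's inequality gives $\|\|w_n\|_{H^b}\|_{L^p(\mu)}\les_p1$. Summing the $p$th powers over $|n|\le M$ gives (i).

Since $\varphi$ is a Schwartz function with integral one, \eqref{brown} also gives
\[
\|\Pi_<[F(w)](t)\|_{L^p(\mu)}+L^{\frac12}\|\Pi_>[F(w)](t)\|_{L^p(\mu)}\les_p\jb{t}^{-2}.
\]
For fixed $(t,x)$, we apply this to $F=|\mathcal M|^{-\frac12}\sum_Pe^{i(l_Px+\vartheta_P(t))}P$. This polynomial has norm one because the monomials in $\mathcal M$ are orthonormal. Now (ii) follows from Bernstein's inequality $\|U_*(t)\|_{L^\infty_x}\les M^{\frac1p}\|U_*(t)\|_{L^p_x}$ and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:tri}]
We may assume that $M/2<N$ and that $p$ is large. By Lemma \ref{LEM:lin}(i), we may absorb $\ind_{[0,T_0]}$ into $\psi$ and replace $v$ by $w$. By duality, we have to bound
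\begin{equation}\label{form}
\int_\R\sum_{\substack{\nn\in\G_N\\ M/2<n_{\max}\le M}}e^{-it\Omega}f^1_{n_1}\cj{f^2_{n_2}}f^3_{n_3}\cj{f^4_{n_4}}\,dt.
\end{equation}
Here $f^4=\phi$, one of $f^1,f^2,f^3$ is $\psi$, the other two are $w$, and $\psi,\phi$ lie in the unit ball of $X^{0,b}_2$.

Restrict the sum to $J\le|j|<2J$ and $K\le|k|<2K$, where $J,K\le2M$ are dyadic. Exchanging the indices $1$ and $3$ if necessary, we assume that $J\le K$. Put
\[
L=JKM^{\al-2}.
\]
We apply $1=\Pi_<+\Pi_>$ to each factor in \eqref{form}, with one convention: if $f^1=\psi$, then the product $\cj{w_{n_2}}w_{n_3}$ counts as a single factor. By Lemma \ref{LEM:phase}, $|\Omega|\gtrsim L$. Hence the term in which every factor carries $\Pi_<$ vanishes, provided $c_0$ is small. Fix one of the other terms.

Next we separate the variables. The constraint on $n_{\max}$ is the difference of two constraints of the form $n_{\max}\le M'$ with $M'\le M$, and we treat these separately. We write
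\[
\ind_{\{K\le|k|<2K\}}=\int_\T e^{iy(n_3-n_4)}\nu(y)\,dy,
\qquad \|\nu\|_{L^1}\les\log(2M).
\]
We also split the range of $n_4$ into $O(M)$ intervals $I$ of length $K$. If $n_4\in I$, then every $n_i$ lies in the concentric interval $I^*$ of length $10K$.

Fix $I$ and $y$. We include in $f^i$ the operator $\Pi_*$, the restriction to $|n_i|\le M'$, and the restriction to $I^*$ (to $I$ if $i=4$). For $i=3,4$ we also include the factor $e^{iyn_i}$. It remains to bound
\[
Q_{I,y}=\sum_{J\le|j|<2J}\int_\R Z_j(f^1,f^4)\,\cj{Z_j(f^2,f^3)}\,dt,
\]
where $\Pi_*$ acts on $\cj{w_{n_2}}w_{n_3}$ as a whole if $\psi$ is in the first position. We claim that
\begin{equation}\label{claim}
|Q_{I,y}|\les\Xi_{I,y}^2\,M^{2\eps}(JK)^{\frac12}L^{-\frac12+2\eps}\,
\|\ind_{I^*}\psi\|_{X^{0,b}_2}\|\ind_I\phi\|_{X^{0,b}_2}.
\end{equation}
Here $\Xi_{I,y}$ is the sum of $1$, of $\|\PP_Mw\|_{X^{0,b}_\infty}$, and of the quantities
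\[
|\mathcal M|^{-\frac12}\big(\|U_<\|_{L^q_tL^\infty_x}+L^{\frac12}\|U_>\|_{L^q_tL^\infty_x}\big)
\]
for the boundedly many fields $U_*$ that appear below. It does not depend on $\psi$ or $\phi$.

\smallskip\noindent
\emph{Case 1: $\psi$ is in the first position.} The function
\[
U_*=\sum_{J\le|j|<2J}\cj{Z_j(f^2,f^3)}\,e^{-ijx}
\]
has the form in Lemma \ref{LEM:field}(ii), with $|\mathcal M|\les JK$. Moreover,
\[
|Q_{I,y}|=\Big|\int_{\R\times\T}U_*\cdot S(t)f^1\cdot\cj{S(t)f^4}\,dx\,dt\Big|
\le\|U_*\|_{L^q_tL^\infty_x}\|f^1\|_{L^r_t\ell^2}\|f^4\|_{L^2_t\ell^2}.
\]
One of the three factors carries $\Pi_>$, so \eqref{claim} follows from \eqref{mod}.

\smallskip\noindent
\emph{Case 2: $\psi$ is in the second or third position.} Each of the two pairs $(f^1,f^4)$ and $(f^2,f^3)$ now consists of one factor $f$ built from $w$ and one factor $h$ built from $\psi$ or $\phi$. Choose a pair that contains $\Pi_>$. For this pair, Plancherel's theorem in $x$ gives
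\[
\|Z_j\|_{\ell^2_jL^2_t}\le\|S(t)f\|_{L^q_tL^\infty_x}\|h\|_{L^r_t\ell^2}.
\]
The field $S(t)f$ has the form in Lemma \ref{LEM:field}(ii), with $|\mathcal M|\les K$. By \eqref{mod}, this pair contributes the factor $\Xi_{I,y}K^{\frac12}L^{-\frac12+2\eps}$. For the other pair, we apply Lemma \ref{LEM:bil} to each of the $2J$ values of $j$, which contributes $\Xi_{I,y}J^{\frac12}K^{2\eps}$. The Cauchy--Schwarz inequality in $(j,t)$ gives \eqref{claim}.

\smallskip
The intervals $I^*$ have bounded overlap, so we may sum \eqref{claim} over $I$ by Cauchy--Schwarz. Lemma \ref{LEM:field} with exponent $2p$ gives
\[
\big\|\max_I\Xi_{I,y}^2\big\|_{L^p(\mu)}\les_pM^{\frac2p}\le M^\eps,
\]
uniformly in $y$. Finally, we integrate in $y$ and sum over $J$ and $K$. Since $L\les M^\al$, we obtain
\[
\|\Lambda_M\|_{L^p(\mu)}\les_p(\log2M)^3M^{(2\al+3)\eps-\frac{\al-2}2}
\les M^{(2\al+4)\eps-\frac{\al-2}2}=M^{-\frac{\al-2}4}.\qedhere
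\]
\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:proof}

Set
\[
\rho=\min\Big(\frac{\al-2}{32},\frac1{12}\Big),\qquad T_0=\frac\rho{20}.
\]
By a \emph{test function} we mean a Lipschitz function of finitely many coordinates with values in $[-1,1]$. The test functions span a dense subspace of $L^2(\mu)$. The theorem will follow from the next proposition.

\begin{proposition}\label{PROP:long}
Let $F$ be a test function. Let $N<\infty$ and $N\le N'\le\infty$, and let $\widetilde u$ be a white noise solution at level $N'$. For $t_0\in\R$ and $0\le t\le T_0$,
\[
\big\|F\big(\Phi^N_{-t}(\widetilde u(t_0+t))\big)-F(\widetilde u(t_0))\big\|_{L^2}=o(1)
\]
as $N\to\infty$. The rate depends only on $F$ and on the constants in \eqref{sol}.
\end{proposition}

We first control the linearized flow on a large set. Let $v$ solve \eqref{sys}. For $|n|\le N$ and dyadic $M\le2N$, define
\[
e_n=\exp\Big(\int_0^{T_0}|v_n|^2dt\Big),\qquad
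\Theta_M=M^{7\rho}\Lambda_M+M^{-\rho}\max_{|n|\le\min(M,N)}e_n,
\]
and $\Theta=\max_M\Theta_M$. These are locally Lipschitz functions of $\PP_Nu_0$. By Jensen's inequality and invariance,
\[
\E\,e_n^{10/\rho}\le\frac1{T_0}\int_0^{T_0}\E\exp\big(\tfrac12|v_n(t)|^2\big)dt=2.
\]
Together with Proposition \ref{PROP:tri}, this gives $\E\,\Theta_M^{10/\rho}\les M^{-9}$. Hence, uniformly in $N$,
\begin{equation}\label{tail}
\mu(\Theta_M\ge1)\les M^{-9},\qquad \mu(\Theta\ge R)\les R^{-1}\quad\text{for }R\ge1.
\end{equation}

\begin{lemma}\label{LEM:linflow}
Let $R\ge1$ and $\Theta(u_0)\le2R$. Let $\psi=(\psi_n)_{|n|\le N}$ solve the linearization of \eqref{sys} around $v$. Then
\[
\|\psi(t')\|_{H^{-3\rho}}\le C_R\|\psi(t)\|_{H^{-\rho}}
\]
for all $t,t'\in[0,T_0]$, with $C_R$ independent of $N$.
\end{lemma}

\begin{proof}
On $[0,T_0]$, we have
\[
\partial_t\psi_n=i\ld\big(2|v_n|^2\psi_n+v_n^2\cj{\psi_n}\big)+\sum_M(\mathcal B_M\psi)_n.
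\]
Let $E_n(t)$ be the real $2\times2$ fundamental matrix of this equation with the sum omitted, normalized by $E_n(0)=\mathrm{Id}$. The term $2i\ld|v_n|^2\psi_n$ does not change the modulus, so $\|E_n(t)^{\pm1}\|\le e_n$. It follows that $\int_0^{T_0}\|\partial_tE_n^{\pm1}\|\,dt\le3e_n^2$. By Lemma \ref{LEM:lin}(i), for $|n|\le M$ the matrices $\ind_{[0,T_0]}E_n^{\pm1}$ are multipliers on $H^{\pm b}(\R)$ of norm $\les R^2M^{2\rho}$.

Put $\zeta_n=E_n^{-1}\psi_n$, so that $\partial_t\zeta=\sum_ME^{-1}\mathcal B_ME\zeta$. The operator $\mathcal B_M$ is local in time and involves only the frequencies $|n|\le M$. Hence, for any compact interval $I\subset[0,T_0]$,
\begin{align*}
\|\ind_I\partial_t\zeta\|_{X^{-2\rho,-b}_2}
&\les\sum_M(R^2M^{2\rho})^2\cdot RM^{-7\rho}\cdot M^{2\rho}\,\|\ind_I\zeta\|_{X^{-2\rho,b}_2}\\
&\les R^5\|\ind_I\zeta\|_{X^{-2\rho,b}_2}.
\end{align*}
If $|I|^{1-2b}R^5$ is small, Lemma \ref{LEM:lin}(ii) gives
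\[
\sup_I\|\zeta\|_{H^{-2\rho}}\le C_R\inf_I\|\zeta\|_{H^{-2\rho}}.
\]
We cover $[0,T_0]$ by $O_R(1)$ such intervals. Since $e_n\les R\jb{n}^\rho$, passing from $\psi$ to $\zeta$ and back costs $\rho$ derivatives each time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:long}]
Take $N$ so large that $F$ depends only on the modes $|n|\le N$. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$, set
\[
G_0=F\cdot\chi(\Theta/R),\qquad G_t=G_0\circ\Phi^N_{-t}.
\]
We first show that
\begin{equation}\label{grad}
\E\|\nabla G_t\|_{H^\rho}^2\le C_{R,F},\qquad 0\le t\le T_0,
\end{equation}
uniformly in $N$. We differentiate at $u_0$ in the direction $\psi(0)$, where $\psi$ solves the linearized equation. The derivative of $G_0$ vanishes almost everywhere on $\{\Theta\ge2R\}$, so we assume that $\Theta(u_0)<2R$.

The operator $\mathcal B_M$ is quadratic in $v$ and involves $O(M^2)$ pairs $(j,k)$. For each pair, we use H\"older's inequality in time, the embedding $H^b\subset L^4$, and Cauchy--Schwarz in $n_4$. This gives, almost everywhere,
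\[
|D\Lambda_M[\psi(0)]|\les M^2\max_{n}\|v_n\|_{L^2(0,T_0)}\max_{n}\|\psi_n\|_{L^\infty(0,T_0)},
\]
with the maxima taken over $|n|\le\min(M,N)$. For these $n$ we also have
\[
|De_n[\psi(0)]|\le2e_n\|v_n\|_{L^2(0,T_0)}\|\psi_n\|_{L^\infty(0,T_0)},
\qquad \|v_n\|_{L^2(0,T_0)}\le e_n\le2RM^\rho.
\]
By Lemma \ref{LEM:linflow},
\[
|D\Theta_M[\psi(0)]|\le C_RM^{2+11\rho}\|\psi(t)\|_{H^{-\rho}}\le C_RM^3\|\psi(t)\|_{H^{-\rho}}.
\]
Almost everywhere, $D\Theta=D\Theta_M$ for some $M$ with $\Theta_M=\Theta$. The derivative of the cutoff contributes only where $\Theta\ge R\ge1$. Therefore
\[
|DG_0[\psi(0)]|\le C_{R,F}\Big(1+\sum_MM^3\ind_{\{\Theta_M\ge1\}}\Big)\|\psi(t)\|_{H^{-\rho}}.
\]
By \eqref{tail}, the factor in parentheses is bounded in $L^2(\mu)$. On the other hand, $DG_0[\psi(0)]$ is the derivative of $G_t$ at $\Phi^N_t(u_0)$ in the direction $S(t)\psi(t)$, and this direction is arbitrary. Now \eqref{grad} follows from duality and invariance.

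Let $m\ge1$ be an integer and put $\tau=t/m$. Since $G_{l\tau}=G_{(l+1)\tau}\circ\Phi^N_\tau$, we have
\begin{equation}\label{tele}
G_t(\widetilde u(t_0+t))-G_0(\widetilde u(t_0))=\sum_{l=0}^{m-1}\big(G_{(l+1)\tau}(V_l)-G_{(l+1)\tau}(W_l)\big),
\end{equation}
where $V_l=\widetilde u(t_0+(l+1)\tau)$ and $W_l=\Phi^N_\tau(\widetilde u(t_0+l\tau))$. Both $V_l$ and $W_l$ have law $\mu$. By \eqref{grad} and Lemma \ref{LEM:approx}, we may replace $G_{(l+1)\tau}$ by an $O(K^\rho)$-Lipschitz function of the modes $|n|\le K$, with an error $C_{R,F}K^{-\rho}$ in $L^2$. By Lemma \ref{LEM:short}, each term in \eqref{tele} then has $L^2$-norm at most
\[
C_{R,F}K^{-\rho}+C_AK^{\rho+\frac12}(N^{-\kappa}+m^{-A}).
\]
Choose $K=m^{2/\rho}$ and $A=2+2/\rho$. By \eqref{tail}, we have $\|F-G_0\|_{L^2(\mu)}\les R^{-\frac12}$. Altogether, the norm in the statement is at most
\[
CR^{-\frac12}+C_{R,F}\big(m^{-1}+m^{1+2/\rho}N^{-\kappa}\big).
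\]
We let $N\to\infty$, then $m\to\infty$, and finally $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Consider the unitary groups $\mathcal U^N_tF=F\circ\Phi^N_t$ on $L^2(\mu)$. Let $0\le t\le T_0$ and $N\le N'<\infty$. Proposition \ref{PROP:long}, with $t_0=0$ and $\widetilde u(t')=\Phi^{N'}_{t'-t}(u_0)$, shows that $\mathcal U^N_{-t}F$ is a Cauchy sequence for every test function $F$. The system \eqref{sys} is invariant under $v_n(t)\mapsto\cj{v_n(-t)}$, so the same holds for $\mathcal U^N_tF$. By density, $\mathcal U^N_t$ converges strongly for $|t|\le T_0$. Products of strongly convergent isometries converge strongly. Hence $\mathcal U^N_t\to\mathcal U_t$ for every $t\in\R$, and $\mathcal U_{t+t'}=\mathcal U_t\,\mathcal U_{t'}$.

(i) Write $v^N$ for the solution of \eqref{sys}. For fixed $n$ and $t$, the sequence $v^N_n(t)$ converges in $L^2(\mu)$. It is Gaussian for each $N$, so it converges in every $L^p(\mu)$. By \eqref{hol1} and Kolmogorov's continuity criterion,
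\[
\sup_{n,N}\E\|v^N_n\|_{C^{1/4}([-T,T])}^p<\infty.
\]
Thus $v^N_n$ converges to a limit $v_n$ in $L^p(\mu;C([-T,T]))$. Since $\sum_n\jb{n}^{sp}<\infty$, dominated convergence gives
\[
\sum_n\jb{n}^{sp}\,\E\sup_{|t|\le T}\big|\ind_{\{|n|\le N\}}v^N_n(t)-v_n(t)\big|^p\longrightarrow0.
\]
This proves (i), with $\Phi_t(u_0)=u(t)=S(t)v(t)$.

(iii) Each $\Phi^N_t(u_0)$ has law $\mu$, and hence so does $\Phi_t(u_0)$. We have $\mathcal U_tF=F\circ\Phi_t$ for test functions, and by density for all $F\in L^2(\mu)$. The group law for $\mathcal U_t$, applied to the coordinates $z_n$, gives the group law for $\Phi_t$.

(iv) Since $\mathcal U^N_t$ converges strongly and $\LL^N_{t_0,t_1}$ converges in norm, Fatou's lemma shows that $v$ satisfies \eqref{hol1} and \eqref{hol2} with $N=\infty$. Thus $u$ is a white noise solution of \eqref{fNLS}. Let $\widetilde u$ be any such solution. Letting $N\to\infty$ in Proposition \ref{PROP:long}, we get
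\[
\Phi_{-t}(\widetilde u(t_0+t))=\widetilde u(t_0)
\]
almost surely, for each $t_0\in\R$ and $0\le t\le T_0$. By (iii), this gives $\widetilde u(t)=\Phi_t(\widetilde u(0))$ almost surely for each $t$.

(ii) Put $Y_tF=F(v(t))$. As in the proof of Lemma \ref{LEM:short}, the bound \eqref{hol2} gives
\[
v_n(t)-v_n(0)=\Big(\int_0^tY\,d\LL^\infty\Big)z_n
\]
in $L^p(\mu)$. Let $\mathcal I^M_n(t)$ be the $n$th Fourier coefficient of $-i\ld\int_0^tS(-t')\PP_M\N(\PP_Mu)\,dt'$. It equals $\big(\int_0^tY\,d\LL^M\big)z_n$ for $|n|\le M$, and it vanishes for $|n|>M$. By Lemmas \ref{LEM:young} and \ref{LEM:fock} and Kolmogorov's criterion,
\[
\Big\|\sup_{|t|\le T}|v_n(t)-v_n(0)-\mathcal I^M_n(t)|\Big\|_{L^p(\mu)}\les_{p,T}M^{-\kappa}+\ind_{\{|n|>M\}}.
\]
Summing the $p$th powers against $\jb{n}^{sp}$ proves (ii).
\end{proof}

\appendix

\section{On functions of white noise}\label{SEC:gauss}

The material here is classical; see \cite{Bog,Jan}. Nelson's hypercontractive estimate states that
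\begin{equation}\label{hyp}
\|F\|_{L^p(\mu)}\le(p-1)^{\frac d2}\|F\|_{L^2(\mu)},\qquad F\in\HH_d,\quad p\ge2.
\end{equation}
Let $\sa_n=\partial_{z_n}$ and $\sfb_n=\partial_{\cj{z_n}}$ be the annihilation operators. By Gaussian integration by parts, their adjoints in $L^2(\mu)$ are the creation operators $\sa_n^*=z_n-\sfb_n$ and $\sfb_n^*=\cj{z_n}-\sa_n$. The only nonzero commutators are $[\sa_n,\sa_n^*]=[\sfb_n,\sfb_n^*]=1$. The number operator $\mathsf N=\sum_n(\sa_n^*\sa_n+\sfb_n^*\sfb_n)$ satisfies $0\le\mathsf N\le d$ on $\HH_d$.

\begin{lemma}\label{LEM:wick}
Let $l,l'\ge1$ with $l+l'\le4$. Let $\mathsf c_{\mathbf m}$, $\mathbf m\in\Z^l$, denote a product of $l$ annihilation operators of fixed types with indices $\mathbf m$. Define $\mathsf c'_{\mathbf m'}$, $\mathbf m'\in\Z^{l'}$, in the same way. Then $\mathcal W=\sum\mathcal K(\mathbf m,\mathbf m')\,\mathsf c_{\mathbf m}^*\mathsf c'_{\mathbf m'}$ satisfies
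\[
\|\mathcal W\|_{\HH_d\to\HH_{d+2}}\le(d+2)^2\|\mathcal K\|_{\ell^2(\Z^{l'})\to\ell^2(\Z^l)}.
\]
\end{lemma}

\begin{proof}
The operator $\mathcal W$ raises the degree by at most $l-l'\le2$. For $F\in\HH_d$ and $G\in\HH_{d+2}$, we have
\[
|\jb{\mathcal WF,G}|\le\|\mathcal K\|\Big(\sum_{\mathbf m'}\|\mathsf c'_{\mathbf m'}F\|_{L^2}^2\Big)^{\frac12}\Big(\sum_{\mathbf m}\|\mathsf c_{\mathbf m}G\|_{L^2}^2\Big)^{\frac12}.
\]
Now apply the bound on $\mathsf N$ once for each index.
\end{proof}

\begin{lemma}\label{LEM:approx}
Let $\rho>0$. Let $G$ be a locally Lipschitz function of finitely many coordinates, with values in $[-1,1]$, such that $\E\|\nabla G\|_{H^\rho}^2\le B^2$. For every $K\ge1$, there is a function $G^K$ of the coordinates $|n|\le K$ such that
\[
\|G-G^K\|_{L^2(\mu)}\les BK^{-\rho},\qquad |G^K(z)-G^K(z')|\les K^\rho\|\PP_K(z-z')\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
Let $G'$ be the conditional expectation of $G$ given the coordinates $|n|\le K$. The Gaussian Poincar\'e inequality in the other coordinates gives $\|G-G'\|_{L^2}\les BK^{-\rho}$. Put $G^K=e^{-\delta\mathsf N}G'$ with $\delta=K^{-2\rho}$. By the spectral theorem,
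\[
\|G'-G^K\|_{L^2}^2\le\delta\|\mathsf N^{\frac12}G'\|_{L^2}^2\les\delta B^2.
\]
Differentiating Mehler's formula gives the dimension-free bound $\|\nabla G^K\|_{\ell^2}\les\delta^{-\frac12}\|G'\|_{L^\infty}\le K^\rho$.
\end{proof}

\end{document}
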